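# One non-contractible Hamiltonian orbit forces linearly many orbits of every large prime period

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a Hamiltonian diffeomorphism of a closed atoroidal symplectic manifold has a non-degenerate one-periodic orbit in a non-trivial free homotopy class $\alpha$. We prove, with no further hypothesis, that for every large prime $p$ it has at least $cp$ simple orbits of period $p$ in the class $\alpha^p$. Hence the number of simple non-contractible orbits of period at most $k$ grows at least like $k^2/\log k$. We prove a version for all semipositive manifolds, which includes torsion homology classes. Earlier results gave one orbit, of period either $p$ or the next prime, and growth $k/\log k$. The main new tool is a bound, independent of the period, on the boundary depth of Floer complexes with suitable local coefficients.

## 1. Introduction

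Let $(M^{2n},\omega)$ be a closed connected symplectic manifold and $H\colon \mathbb R/\mathbb Z\times M\to\mathbb R$ a smooth Hamiltonian. A $k$-periodic orbit is a solution $x\colon\mathbb R/k\mathbb Z\to M$ of $\dot x=X_H(x)$, where $i_{X_H}\omega=-dH$. It is *simple* if it is not an iterate of an orbit of smaller integer period. When counting orbits we identify those that differ by an integer time shift. We write $[\![x]\!]$ for the free homotopy class of $x$.

A one-periodic orbit $\gamma$ is *homologically non-trivial* if it is isolated and its local Floer homology $HF^{loc}(\gamma;\mathbb Q)$ is non-zero. This holds if $\gamma$ is non-degenerate or, more generally, is isolated with non-zero fixed point index.

A class in $H^2(M;\mathbb R)$ is *atoroidal* if it vanishes on every map $T^2\to M$. The manifold is *semipositive* if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. This holds if $\omega$ or $c_1$ is atoroidal, if $M$ is monotone, or if $\dim M\le6$.

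### Known results

Let $\gamma$ be a homologically non-trivial one-periodic orbit with $[\gamma]\ne0$ in $H_1(M;\mathbb Z)/\mathrm{Tor}$, and suppose that this homology class contains finitely many one-periodic orbits. For atoroidal $\omega$, Gürel [Gü] proved:

> $(*)$ For every large prime $p$ there is a simple orbit in the class $p[\gamma]$ whose period is either $p$ or the next prime $p'$.

Ginzburg and Gürel [GG2] located this orbit in the class $[\![\gamma]\!]^p$. They also treated toroidally monotone manifolds under additional assumptions, and some null-homologous classes, for instance when $\pi_1(M)$ is torsion-free hyperbolic. Orita [O1, O2] treated tori and further families of manifolds. Sugimoto [Su] proved $(*)$ for all semipositive manifolds. Bai, Shelukhin, Wilkins and Xu [BSWX] proved it for all closed symplectic manifolds, using the foundations in [BX].

In these generalizations the quantitative conclusion is still $(*)$. It gives $\mathrm{const}\cdot k/\log k$ orbits of period at most $k$. On surfaces, stronger growth results are known by two-dimensional methods; see [LC].

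### New results

In the following statements, $\gamma$ is a homologically non-trivial one-periodic orbit of $H$ and $\alpha=[\![\gamma]\!]\ne1$. Note that $\alpha^p\neq1$ for all large primes $p$.

**Theorem A.** *Suppose that $\omega$ is atoroidal. Then there is $c>0$ such that, for every sufficiently large prime $p$, there are at least $cp$ simple $p$-periodic orbits in the class $\alpha^p$, with pairwise distinct actions.*

Compared with Gürel's theorem, the period is exactly $p$, one orbit is replaced by $cp$ orbits, and both the homological hypothesis and the finiteness hypothesis are removed. The linear order of the bound on the number of actions is optimal (§7).

For more general manifolds we use two hypotheses.

* **(Q)** $\alpha$ has non-trivial image in some finite quotient of $\pi_1(M)$.
* **(F)** For some $p_0$, only finitely many one-periodic orbits $x$ satisfy $[\![x]\!]^p=\alpha^p$ for some prime $p\ge p_0$.

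Condition (Q) holds if $[\gamma]\ne0$ in $H_1(M;\mathbb Z)$, torsion classes included. It holds for every $\alpha\neq 1$ if $\pi_1(M)$ is residually finite. The orbits in (F) are homologous to $\gamma$ modulo torsion. So the hypotheses of $(*)$ imply (Q) and (F).

**Theorem B.** *Suppose that $M$ is semipositive and that (Q) and (F) hold. Let $\mathcal S_p$ be the set of simple $p$-periodic orbits in the class $\alpha^p$. There is $c>0$ such that for every sufficiently large prime $p$:*

1. *Either $\mathcal S_p$ is infinite, or $\sum_{y\in\mathcal S_p}\dim HF^{loc}(y;\mathbb F_p)\ge cp$. In particular $\mathcal S_p\ne\emptyset$, and $\#\mathcal S_p\ge cp$ if these orbits are non-degenerate.*
2. *If $c_1$ is atoroidal, as it is for tori with linear symplectic forms, then $\#\mathcal S_p\ge cp$ with no non-degeneracy assumption.*

**Corollary C.** *In the situations of Theorem A and Theorem B(2), there are at least $\mathrm{const}\cdot k^2/\log k$ simple non-contractible orbits of period at most $k$, for large $k$. On a semipositive manifold with residually finite fundamental group, every non-contractible homologically non-trivial one-periodic orbit forces infinitely many simple non-contractible orbits.*

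The first assertion follows by summing over primes $p\le k$. The second follows from Theorem B, because if (F) fails there are already infinitely many non-contractible one-periodic orbits.

We make no claim for manifolds that are not semipositive. For those, [BSWX] remains the best result.

### Method and credits

The proofs of $(*)$ compare the periods $p$ and $p'$. We work with the single period $p$, and twist the Floer complex by a local system with non-trivial monodromy along the rotation of loops. Rotation by one unit of time is homotopic to the identity at a cost in action that does not depend on the period. With our coefficients, rotation minus the identity is invertible. So all bars of the twisted barcode are uniformly short (Proposition 3.1). Smith theory shows that their total length is of order at least $p$, even when each orbit is counted once rather than $p$ times.

The comparison of loop rotation with the identity goes back to Polterovich and Shelukhin [PS]. Local systems on loop spaces were used to obtain vanishing results in [AFO]. Playing a boundary depth bound against Smith theory is Shelukhin's strategy for contractible orbits [Sh]. The change of weights in §6 follows [Sh, Su].

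Besides standard Floer theory, we use the $\mathbb Z/p$-equivariant Floer complex and pants product of Seidel [Se] and Shelukhin–Zhao [SZ]. They are recalled in §4.

## 2. Floer complexes with local coefficients

After reparametrizing time, we assume that $H_t=0$ for $t$ near $\mathbb Z$. The letter $K$ denotes a $C^\infty$-small perturbation of $H$ with the same property, whose orbits of the periods under consideration are non-degenerate. The perturbation is always chosen after the period.

### 2.1. Surfaces and weights

We use the cylinders $Z_k=\mathbb R\times\mathbb R/k\mathbb Z$ and the $p$-legged pants. The latter is the $p$-fold cyclic cover of $Z_1$, branched at one point off the line $\{t=0\}$, with $p$ ends of period $1$ at $-\infty$ and one end of period $p$ at $+\infty$. Each of these surfaces has a projection $(s,t)$ to $Z_1$. Ends at $-\infty$ are inputs.

Let $w$ be a map from such a surface to $M$, asymptotic to orbits of $K$. Its *weight* and *energy* are
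$$e_K(w)=\int (t,w)^*(\omega-dK\wedge dt),\qquad \mathcal E(w)=\tfrac12\int\big(|\partial_sw|^2+|\partial_tw-X_K|^2\big)\,ds\,dt .$$
If $\partial_sw+J(\partial_tw-X_K)=Y$ for a compatible, domain-dependent $J$, then
$$\mathcal E(w)=e_K(w)+\tfrac12\|Y\|_{L^2}^2. \tag{2.1}$$
The weight is a homotopy invariant relative to the ends and is additive under gluing.

If $\omega$ is atoroidal, the action $\mathcal A_K(x)=-\int_\Pi\omega+\int K_t(x)\,dt$ is defined on each free homotopy class, using a cylinder $\Pi$ from a reference loop to $x$. A cylinder from $x$ to $y$ then has weight $\mathcal A_K(x)-\mathcal A_K(y)$.

### 2.2. Sphere bubbles

We follow Hofer and Salamon [HS]; see also [MS]. Fix a generic compatible $J_0$. By semipositivity it has no holomorphic spheres of negative Chern number. Given an energy bound, Gromov compactness provides a contractible neighbourhood $\mathcal U$ of $J_0$ in which no $J$ has such a sphere of area below that bound.

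All our almost complex structures take values in such a $\mathcal U$, and all the sets $\mathcal U$ lie in one fixed small neighbourhood of $J_0$. For generic data, moduli spaces of dimension at most one and of bounded energy then have no bubbles, however many auxiliary parameters there are. Indeed, a bubble of positive Chern number lowers the dimension by at least two, and spheres of Chern number zero sweep out a set of codimension four.

For the ordinary Floer differential, a generic $J_t$ works for all energies at once. If $\omega$ is atoroidal there are no spheres at all.

### 2.3. Coefficients

For a field $\Bbbk$, let
$$\Lambda_0=\Big\{\sum a_iq^{\lambda_i}: a_i\in\Bbbk,\ 0\le\lambda_i\to\infty\Big\},\qquad R_E=\Lambda_0/(q^E).$$
We denote the maximal ideal of either ring by $\mathfrak m$.

Let $N\to M$ be a connected covering, possibly infinite. Let $L$ be a rank one local system of $\Bbbk$-vector spaces on $N$, with holonomy $\chi\colon H_1(N;\mathbb Z)\to\Bbbk^\times$. For a $k$-periodic loop $x$ in $N$ put
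$$\mathcal L_x=\bigotimes_{j\in\mathbb Z/k}L_{x(j)} .$$
This line is canonically unchanged by integer time shifts of $x$.

On each of our surfaces, the preimage of $\{t=0\}\subset Z_1$ is a union of disjoint lines running from the inputs to the output. For a map $w$ to $N$, parallel transport along these lines gives an isomorphism from the tensor product of the input lines $\mathcal L$ to the output line. This isomorphism is homotopy invariant, multiplicative under gluing, and compatible with deck transformations of the surface.

For a free homotopy class $\beta$ in $N$, let
$$CF_k(\beta)=\bigoplus_x o_x\otimes\mathcal L_x\otimes R_E .$$
Here $x$ runs over the parametrized $k$-periodic orbits of $K$ in $N$ in the class $\beta$, and $o_x$ is the orientation line. The differential $d$ counts rigid Floer cylinders $w$, each with its parallel transport and the factor $q^{e_K(w)}$.

All data are pulled back from $M$. So moduli spaces in $N$ with given ends are unions of components of moduli spaces in $M$, and no compactness issue arises from the covering. If $\omega$ is atoroidal, the action takes finitely many values on the generators, and we may omit the truncation and set $q=1$.

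### 2.4. Local Floer homology

We use the following standard facts about an isolated orbit $x$ of $H$; see [GG1] and [Su, §2.3].

* **(L1)** Given a small tube around the graph of $x$, there is an energy threshold with the following property. For all $K$ close to $H$, a Floer cylinder with energy below the threshold and one end in the tube stays in the tube. The same holds for continuation cylinders that change only $J$. The orbits and cylinders in the tube form the local complex, which computes $HF^{loc}(x)$. The system $\mathcal L$ is trivial there.
* **(L2)** $HF^{loc}(x)$ is supported in at most $2n+1$ consecutive degrees. For all large primes $p$, the iterate $x^p$ is isolated and $\dim HF^{loc}(x^p;\Bbbk)=\dim HF^{loc}(x;\Bbbk)$.

The local complex is finitely generated and defined over $\mathbb Z$. Hence $\dim HF^{loc}(x;\Bbbk)$ is bounded independently of $\Bbbk$, and $HF^{loc}(\gamma;\Bbbk)\ne0$ for every field.

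### 2.5. Discreteness of weights

A *type* is a pair consisting of a period and a free homotopy class in $M$. Fix finitely many types, and a Hamiltonian $G$ with finitely many orbits of these types. We will take $G=K$ or $G=H$.

The graphs of these orbits form a finite union $O$ of disjoint circles in $X=\mathbb R/\mathbb Z\times M$. Let $U$ be a tubular neighbourhood of $O$. If $K$ is close to $G$, the graphs of its orbits of the given types lie in $U$. A map $w$ with such ends defines a class $[w]\in H_2(X,U;\mathbb Z)\cong H_2(X,O;\mathbb Z)$. Put
$$e_G(w)=\langle\omega-dG\wedge dt,[w]\rangle .$$
Let $\delta(x)$ be the $K$-action of $x$ minus the $G$-action of the nearby $G$-orbit, computed with a short cylinder. Then
$$e_K(w)=e_G(w)+\sum_{\text{inputs }x}\delta(x)-\delta(\text{output}), \tag{2.2}$$
and $\delta\to0$ uniformly as $K\to G$.

**Lemma 2.1.** *For $K$ close to $G$, the function $e_G$ takes finitely many values on maps of bounded energy. There is $\epsilon>0$, independent of $K$ and $J$, such that $\mathcal E(w)<\epsilon$ implies $e_G(w)=0$.*

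*Proof.* By Arzelà–Ascoli there is $\eta>0$ such that a loop $x$ of one of the given types, whose graph is not contained in $U$, satisfies $\|\dot x-X_G\|_{L^2}\ge2\eta$. For $K$ close to $G$ it therefore satisfies $\|\dot x-X_K\|_{L^2}\ge\eta$.

Represent a basis of $H^2(X,U;\mathbb R)$ by closed forms $\nu$ that vanish on $U$. Compute $\int(t,w)^*\nu$ by integrating first over the circles on which $s$ is constant. A circle whose graph lies in $U$ contributes zero. Any other circle contributes at most
$$\mathrm{const}\,\|\partial_sw\|_{L^2}\big(1+\|\partial_tw\|_{L^2}\big)\le \mathrm{const}'\,\|\partial_sw\|_{L^2}\,\|\partial_tw-X_K\|_{L^2},$$
by the lower bound $\eta$. So the norm of $[w]$ in $H_2(X,U;\mathbb R)$ is at most $\mathrm{const}\cdot\mathcal E(w)$. Both assertions follow because $[w]$ lies in a lattice. ∎

## 3. A bound on the boundary depth for all periods

**Proposition 3.1.** *There is a constant $C>0$, depending only on an upper bound for $\|K\|_{C^1}$, with the following property. Let $k\ge3$, and let $\beta$ be a class with $\chi(\beta)^k\ne1$. Then for every $E$, multiplication by $q^C$ is null-homotopic on $CF_k(\beta)$.*

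*If $\omega$ is atoroidal and we set $q=1$, then $\mathrm{id}=dh+hd$ for a map $h$ that raises the action by at most $C$.*

The constant does not depend on $k$, $\beta$, $N$, $L$ or $\Bbbk$.

*Proof.* Consider one-forms $A=F\,ds+G\,dt$ on $Z_k$, with values in $C^\infty(M)$, that equal $K_t\,dt$ for large $|s|$. Such a form gives the continuation equation
$$\partial_sw-X_F+J(\partial_tw-X_G)=0 .$$
Its curvature is $\mathcal R_A=\partial_sG-\partial_tF+\{F,G\}$, with the appropriate sign convention for the bracket. The energy $\int|\partial_sw-X_F|^2$ of a solution differs from $e_K(w)$ by the integral of $\mathcal R_A$ along $w$. Hence
$$e_K(w)\ge-\|\mathcal R_A\|,\qquad\text{where }\ \|\mathcal R_A\|=\int_{Z_k}\max_M|\mathcal R_A|\,ds\,dt. \tag{3.1}$$

Fix a smooth function $\rho(s)$ equal to $0$ for $s\le-1$ and to $1$ for $s\ge1$. Put $\tau=t-\rho(s)$ and
$$A^{\rm id}=K_t\,dt,\qquad A^{\rm rot}=K_\tau\,d\tau .$$
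Both forms are flat. They agree for $|s|\ge1$ because $K$ is one-periodic.

**Step 1. These two forms are joined by a path with $\|\mathcal R_A\|$ bounded independently of $k$.**

The straight path gives only a bound of order $k$, so we change one time block at a time. Let $\kappa$ be the form on $\mathbb R/k\mathbb Z$ equal to $K_t\,dt$ on $[0,1]$ and to zero elsewhere. It is smooth because $K$ vanishes near integer times. Define flat forms on $Z_k$ by
$$a_j=(t-j)^*\kappa,\qquad b_j=(\tau-j)^*\kappa .$$
The block $a_j$ stays in $[j,j+1]$, while $b_j$ moves from $[j,j+1]$ to $[j+1,j+2]$. We have $A^{\rm id}=\sum_{j=0}^{k-1} a_j$ and $A^{\rm rot}=\sum_{j=0}^{k-1} b_j$.

Fix $f(s)$ equal to $1$ for $s\le-2$ and to $0$ for $s\ge-1$, and put $g(s)=f(-s)$. For $0\le m\le k-1$ let
$$A_m=\sum_{j=0}^{m-1}a_j+g\,a_m+\sum_{j=m}^{k-2}b_j+f\,a_{k-1}.$$
This form deletes the last block, slides the blocks $m,\dots,k-2$ forward, and inserts a block at position $m$. It equals $K_t\,dt$ for $|s|\ge2$. Its summands have disjoint supports, so its curvature is supported in the two unit squares $[-2,-1]\times[k-1,k]$ and $[1,2]\times[m,m+1]$.

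Consider the piecewise linear path through $A^{\rm rot},A_0,\dots,A_{k-1},A^{\rm id}$. The successive differences are
$$\begin{aligned}A^{\rm rot}-A_0&=b_{k-1}-g\,a_0-f\,a_{k-1},\\ A_{m+1}-A_m&=(1-g)\,a_m+g\,a_{m+1}-b_m,\\ A^{\rm id}-A_{k-1}&=(1-f-g)\,a_{k-1}.\end{aligned}$$
Each is supported in the product of $[-2,2]$ with an interval of length two. So at every point of the path, the curvature is supported in a set of area at most $10$. It is bounded pointwise in terms of $\|K\|_{C^1}$. Hence $\|\mathcal R_A\|\le C-1$ along the path, for a constant $C$ as in the statement.

**Step 2. The chain homotopy.**

With an $s$-independent $J$, the continuation map of $A^{\rm id}$ is the identity. Let $\Phi$ be the continuation map of $A^{\rm rot}$. Since $A^{\rm rot}$ is flat, all its solutions have weight at least zero. Those of weight zero are regular by Step 3, and the others are regular for generic $J$.

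Perturb the interior of the path of Step 1 slightly to make it regular, keeping $\|\mathcal R_A\|\le C$. Count the rigid solutions $w$ of the parametrized problem, each with its parallel transport and the factor $q^{C+e_K(w)}$. By (3.1) the exponents are non-negative. We obtain a map $h_0$ with
$$q^C(\Phi-1)=dh_0+h_0d. \tag{3.2}$$

**Step 3. $\Phi-1$ is invertible.**

The solutions of weight zero for $A^{\rm rot}$ are the maps $w(s,t)=x(t-\rho(s))$, where $x$ is an orbit. The shear $(s,t)\mapsto(s,\tau)$ turns such a solution into the trivial cylinder over $x$. It turns the equation into Floer's equation for another complex structure on $Z_k$, which is standard at the ends.

For every such complex structure and every $J$, the linearized operator at a trivial cylinder has index zero. It is also injective: by the linearized energy identity, an element of the kernel is parallel for the linearized flow, and it decays at the ends. So $w$ is regular. Deforming the complex structure to the standard one shows that $w$ induces the tautological identification of $o_x$ with $o_{x(\cdot-1)}$. The $k$-fold composite of these identifications is the identity.

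Let $\Phi_0$ be the weight zero part of $\Phi$. By the above, $\Phi_0^k$ acts on $o_x\otimes\mathcal L_x$ by the monodromy of $\mathcal L$ along a full backward rotation of $x$. During that rotation each of the $k$ points $x(j)$ goes once around the loop. Therefore
$$\Phi_0^k=\chi(\beta)^{-k}\cdot\mathrm{id}.$$
Thus $\Phi_0^k-1$ is a non-zero scalar, and so $\Phi_0-1$ is invertible. The weights occurring in $\Phi-\Phi_0$ are bounded below by a positive number. A finite geometric series therefore inverts $\Phi-1$ over $R_E$.

Applying the chain map $(\Phi-1)^{-1}$ to (3.2) gives $q^C=dh+hd$, with $h=(\Phi-1)^{-1}h_0$.

In the atoroidal case, weights are differences of actions and take finitely many values. The same argument then works with $q=1$. The map $(\Phi-1)^{-1}$ does not raise the action, and $h_0$ raises it by at most $C$. ∎

From now on $C$ is fixed so that the proposition holds for all $K$ near $H$.

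## 4. The equivariant complex and the pants product

We recall the construction of [Se, SZ]. It is extended to monotone manifolds in [Sh], and to non-contractible orbits on semipositive manifolds in [Su]. We need it only below a fixed energy, where §2.2 excludes bubbling.

Let $p$ be an odd prime, let $\Bbbk$ have characteristic $p$, and let $\hat\alpha$ be a free homotopy class in $N$. Put
$$CF_p=CF_p(\hat\alpha^p),\qquad CF_1=\bigoplus_{\beta^p=\hat\alpha^p}CF_1(\beta).$$

Let $V$ be a complex with an action of $\mathbb Z/p=\langle\sigma\rangle$. Its Tate complex is $\widehat C(V)=V((u))\langle\theta\rangle$, where $|u|=2$ and $|\theta|=1$, with differential
$$x\mapsto dx+(1-\sigma)x\,\theta,\qquad x\theta\mapsto-(dx)\theta+u(1+\sigma+\dots+\sigma^{p-1})x. \tag{4.1}$$
It is acyclic if $V$ is acyclic, or if $V$ is a free $\Bbbk[\mathbb Z/p]$-module with zero differential.

**The equivariant complex** is $B=(CF_p[[u]]\langle\theta\rangle,d_{eq})$, and $\widehat B$ is obtained by inverting $u$. The differential counts pairs consisting of a gradient line of the standard invariant Morse function on $S^\infty$ and a Floer cylinder for $K$. The almost complex structure depends on the gradient line, and the output is shifted by an integer time. Only $J$ is perturbed, trivial cylinders being automatically regular.

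**The pants product** $P\colon\widehat C(CF_1^{\otimes p})\to\widehat B$ counts the analogous pairs on the $p$-legged pants, with output in the class $\hat\alpha^p$. For transversality one adds an inhomogeneous term $Y$. It is supported in a fixed compact part of the pants and can be taken uniformly as small as we wish.

By Lemma 2.1 with $G=K$, only finitely many weights below $E$ occur in $d_{eq}$ and $P$. By that lemma and (2.1), all weights are non-negative once $Y$ is small.

We use the following results of [SZ].

* **(P1)** $d_{eq}^2=0$, and $P$ is a chain map.
* **(P2)** Modulo $u$, the complex $B$ is the cone of a chain map $T_0-T_1\colon CF_p\to CF_p$. Here $T_0$ is a continuation map that changes only $J$, and $T_1$ is such a map followed by a unit time shift.
* **(P3)** The weight zero part of $d_{eq}$ is (4.1) with $d=0$ and with $\sigma$ the time shift on generators. The solutions of weight zero counted by $P$ stay near a single one-periodic orbit $x$, by the crossing energy estimate [SZ, Proposition 7.1]. They define the local pants product
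$$x^{\otimes p}\otimes\Bbbk((u))\langle\theta\rangle\longrightarrow x^p\otimes\Bbbk((u))\langle\theta\rangle,$$
and this local product is an isomorphism.

The cited papers use trivial coefficients. Passing to $N$ and inserting $\mathcal L$ does not affect these statements. The identities in (P1) come from counting the ends of one-dimensional moduli spaces. On each component, both the existence of a lift with given ends and the transport of §2.3 are constant, and they are compatible with gluing and with the $\mathbb Z/p$-action. Statement (P2) is a description of the moduli spaces involved. The solutions in (P3) have trivial transport.

**Lemma 4.1.** *The weight zero part of $P$ is a quasi-isomorphism between the weight zero parts of the two complexes.*

*Proof.* The weight zero differential of $CF_1$ vanishes. On each side, split the generators into those fixed by $\mathbb Z/p$ and those permuted freely. The free parts are acyclic. The fixed generators are the $x^{\otimes p}$ and the $x^p$ respectively, and (4.1) vanishes on them. Between the fixed parts, $P$ is block diagonal with invertible blocks by (P3). Only finitely many different blocks occur, even if $N$ is infinite, because a block depends only on the projection of $x$ to $M$. So the inverse is defined on Laurent series as well. ∎

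## 5. Proof of Theorem A

Let $a\in\pi_1(M)$ be represented by $\gamma$, and let $N$ be the covering with $\pi_1(N)=\langle a\rangle$. Then $\gamma$ has a closed lift $\hat\gamma$, whose class $\hat\alpha$ generates $\pi_1(N)$.

Fix $m\ge2$ such that $\langle a\rangle$ surjects onto $\mathbb Z/m$. Let $p$ be an odd prime that divides neither $m$ nor the order of $a$, if that order is finite. Take $\Bbbk=\overline{\mathbb F}_p$, and let $\chi(\hat\alpha)$ be a primitive $m$-th root of unity. Then $\chi(\hat\alpha^p)^p\ne1$, so Proposition 3.1 applies to $CF_p$. Also $\hat\alpha$ is the only $p$-th root of $\hat\alpha^p$ in $N$, so $CF_1=CF_1(\hat\alpha)$. We set $q=1$.

An atoroidal form vanishes on spheres, and a cyclic group has no second real homology. Hence $\omega=d\lambda$ on $N$. On $k$-periodic loops in the class $\hat\alpha^k$ use the action
$$\mathcal A_K(x)=-\int_x\lambda+\int K_t(x)\,dt-k\cdot\mathrm{const},$$
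with the constant chosen so that $\mathcal A_H(\hat\gamma)=0$. This is the pull-back of a suitably normalized action on the class $\alpha^k$ in $M$. For cylinders and for pants, the weight equals the total action of the inputs minus the action of the output. Write $CF_k^{<b}$ for the subcomplex generated by the orbits of action less than $b$.

**Lemma 5.1.** *If $CF_p^{<pb}$ is acyclic, then $CF_1^{<b}$ is acyclic.*

*Proof.* Put $V=CF_1^{<b}$. Since weights are non-negative, $P$ restricts to a map $\widehat C(V^{\otimes p})\to\widehat B^{<pb}$. Both sides have finite filtrations by action. The fixed generators on the two sides correspond, because $\mathcal A_K(x^p)=p\mathcal A_K(x)$. By the proof of Lemma 4.1, the map is a quasi-isomorphism on the associated graded complexes. Hence it is a quasi-isomorphism.

Filter $\widehat B^{<pb}$ by the degree in $u$ and $\theta$. This filtration is complete, and its graded pieces are copies of $CF_p^{<pb}$. So $\widehat B^{<pb}$ is acyclic, and therefore so is $\widehat C(V^{\otimes p})$.

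If $V$ had non-zero homology, a one-dimensional complex would be a retract of $V$. The trivial module would then be an equivariant retract of $V^{\otimes p}$. Its Tate homology is non-zero, which is a contradiction. ∎

Let $2\varepsilon$ be the threshold of (L1) for $\gamma$. It does not depend on $p$. Put $I_-=[-\varepsilon,-\varepsilon/2]$ and $I_+=[\varepsilon/2,\varepsilon]$. Let $\Sigma_p$ be the set of actions of the $p$-periodic orbits of $H$ in $M$ in the class $\alpha^p$.

**Lemma 5.2.** *For at least one $I\in\{I_-,I_+\}$, the interval $[b,b+C]$ meets $\Sigma_p$ for every $b\in pI$.*

*Proof.* Otherwise there are $b_\pm\in pI_\pm$ such that both intervals $[b_\pm,b_\pm+C]$ miss $\Sigma_p$. For $K$ close to $H$, they also miss the actions of the generators of $CF_p$. The homotopy $h$ of Proposition 3.1 then preserves $CF_p^{<b_\pm}$, so these two complexes are acyclic. By Lemma 5.1, the complexes $CF_1^{<b_\pm/p}$ are acyclic, and hence so is
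$$CF_1^{<b_+/p}\big/CF_1^{<b_-/p}.$$

For $K$ close to $H$, this quotient contains all the orbits into which $\hat\gamma$ splits. Every cylinder counted by its differential has energy less than $2\varepsilon$. By (L1), the local complex of $\hat\gamma$ is a direct summand. This contradicts $HF^{loc}(\gamma;\Bbbk)\ne0$. ∎

It remains to discard the iterated orbits. By compactness, the one-periodic orbits of $H$ lie in finitely many free homotopy classes $\beta_1,\dots,\beta_r$. Fix an action functional on each $\beta_i$, and let $S_i$ be its set of critical values. This set is compact and has measure zero [HZ].

If $\beta_i^p=\alpha^p$, the actions of the $p$-th iterates of the orbits in $\beta_i$ form a translate of $pS_i$. So the set of $b$ for which $[b,b+C]$ contains the action of an iterated orbit has measure at most
$$p\sum_{i=1}^r\mathrm{Leb}\big(S_i+[-C/p,0]\big)=o(p).$$

Since $p$ is prime, every other $p$-periodic orbit is simple. By Lemma 5.2, the set of $b$ for which $[b,b+C]$ contains the action of a simple orbit in the class $\alpha^p$ has measure at least $p\varepsilon/2-o(p)$. Each action value accounts for a set of measure $C$. Hence for large $p$ there are at least $p\varepsilon/(3C)$ such values. This proves Theorem A. ∎

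## 6. Proof of Theorem B

Now the action is multivalued and its values may be dense, so we count generators instead. The complex $CF_p$ sees each simple orbit $p$ times. We therefore use $B/uB$, which up to homotopy sees it at most twice.

### 6.1. Linear algebra

Let $R=R_E$, over any field. For a finite free complex $X$ over $R$, put $b(X)=\dim H(X/\mathfrak mX)$.

By Gaussian elimination, $X$ is the direct sum of a contractible complex and a *minimal* complex of rank $b(X)$, meaning one whose differential vanishes modulo $\mathfrak m$. A chain map that is a quasi-isomorphism modulo $\mathfrak m$ induces an isomorphism of minimal parts. Since $\Lambda_0$ is a valuation ring, every matrix over $R$ has a Smith normal form, with entries $q^{\lambda_i}$ where $0\le\lambda_i\le E$.

**Lemma 6.1.** *Let $X$ have rank $r$, and suppose that $q^\ell$ is null-homotopic on $X$, with $0<\ell<E$. Then the ideal generated by the minors of $d$ of size $\lceil r/2\rceil$ contains $q^{\ell\lceil b(X)/2\rceil}$.*

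*Proof.* Let $j$ be the number of exponents $\lambda_i\le\ell$ in the Smith form of $d$. Modulo $q^\ell\mathfrak m$, the image of $d$ is generated by $j$ elements. Since $q^\ell=dh+hd$, the module $q^\ell X/q^\ell\mathfrak mX$ lies in a module generated by $2j$ elements.

Over a valuation ring, a finitely generated submodule of such a module is itself generated by $2j$ elements. But $q^\ell X/q^\ell\mathfrak mX$ is a vector space of dimension $r$. So $j\ge\lceil r/2\rceil$.

Exactly $(r-b(X))/2$ of the exponents are zero. Hence the sum of the smallest $\lceil r/2\rceil$ exponents is at most $\ell\lceil b(X)/2\rceil$. ∎

### 6.2. Reductions

By (Q) there is a homomorphism $\psi$ from $\pi_1(M)$ to a finite group with $\psi(a)\ne1$, where $a$ is represented by $\gamma$. In the finite covering with fundamental group $\psi^{-1}\langle\psi(a)\rangle$, the orbit $\gamma$ has a closed lift. Its homology class maps to a generator of $\langle\psi(a)\rangle\cong\mathbb Z/m$, where $m\ge2$.

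Semipositivity, condition (F) and atoroidality of $c_1$ pass to this covering. Suppose that $p$ exceeds its degree. Then simple $p$-periodic orbits project to simple orbits, because the fibre over a fixed point has fewer than $p$ points. The projection preserves local Floer homology, and the number of orbits over a given one is at most the degree. So we may replace $M$ by this covering and take $N=M$.

As before, for large $p$ let $\Bbbk=\overline{\mathbb F}_p$, and let $\chi(\alpha)$ be a primitive $m$-th root of unity.

Let $\mathcal F$ be the finite set of orbits in (F). Apply Lemma 2.1 to $G=H$ and the types of these orbits, and call the resulting constant $2\varepsilon$. It does not depend on $p$.

By (F), finitely many $p$-periodic orbits in the class $\alpha^p$ are iterated. We may assume that $\mathcal S_p$ is finite. Then §2.5 also applies to $G=H$ with the type $(p,\alpha^p)$ included.

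### 6.3. Changing the weights

From now on we replace the factors $q^{e_K(w)}$ by $q^{e_H(w)}$, and we work over
$$R=R_E,\quad E=p\varepsilon,\qquad \widehat R=R\otimes_\Bbbk\Bbbk((u)).$$
The ring $\widehat R$ is $R_E$ for the field $\Bbbk((u))$. By Lemma 2.1, the matrix of $d_{eq}$ has entries in $R\otimes_\Bbbk\Bbbk[[u]]$, and $P$ is defined over $\widehat R$.

By (2.2), the change of weights is conjugation by a diagonal matrix with small exponents. For $K$ close enough to $H$ and $Y$ small enough, it has the following properties.

**(a)** *All new weights are non-negative, and $e_K(w)=0$ implies $e_H(w)=0$.* Indeed, if $e_H(w)\le0$ or $e_K(w)=0$, then $\mathcal E(w)$ is small by (2.1) and (2.2), and Lemma 2.1 applies.

**(b)** *Modulo $\mathfrak m$, the complexes $CF_1$ and $CF_p$ are the direct sums of the local complexes of the orbits of $H$. The map $T_0$ preserves the summands and induces isomorphisms on their homology, while $T_1$ permutes them by the time shift.* This follows from (L1), since cylinders with $e_H=0$ have small energy and cylinders inside a tube have $e_H=0$.

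**(c)** *Every non-zero weight in the differential of $CF_1$ is at least $\varepsilon$.* Such a cylinder has energy at least $2\varepsilon$.

**(d)** *$P$ is a quasi-isomorphism modulo $\mathfrak m$.* To see this, filter both complexes modulo $\mathfrak m$ by the total value of $\delta$ on generators. By (2.2) and $e_K\ge0$, the differentials and $P$ respect these finite filtrations. By (a), their graded parts are exactly the terms with $e_K=0$. Now apply Lemma 4.1.

**(e)** *$q^{C+1}$ is null-homotopic on $CF_p$.* Apply Proposition 3.1 with truncation level $E+1$, and conjugate.

Put $D=B/uB$ and $\ell=2C+2$. We take $p$ so large that $\ell<E$.

**Lemma 6.2.** *Multiplication by $q^\ell$ is null-homotopic on $D$. There is a constant $b_0$, independent of $p$, such that*
$$b(D)\le2b_0+2\sum_{y\in\mathcal S_p}\dim HF^{loc}(y;\mathbb F_p).$$

*Proof.* By (P2), $D$ is the cone of an endomorphism of $CF_p$. Applying the homotopy of (e) to both copies of $CF_p$ shows that $q^{C+1}+\nu$ is null-homotopic on $D$, for some strictly triangular chain map $\nu$. Since $\nu^2=0$, the map $q^\ell=(q^{C+1}+\nu)(q^{C+1}-\nu)$ is null-homotopic.

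By (b), $D/\mathfrak mD$ splits into one summand for each orbit of $H$ up to time shift. An iterated orbit $x^p$ contributes at most $2\dim HF^{loc}(x^p;\Bbbk)$ to $b(D)$. By (F) and (L2), these contributions total at most $2b_0$, for an integer $b_0$ independent of $p$.

A simple orbit $y$ contributes the kernel and the cokernel of $T_0-T_1$ on
$$\bigoplus_{j\in\mathbb Z/p}HF^{loc}\big(y(\cdot+j);\Bbbk\big).$$
Here $T_0$ is invertible on each summand and $T_1$ permutes the summands cyclically. So an element of the kernel is determined by one of its components. The kernel and the cokernel have equal dimension, which is therefore at most $\dim HF^{loc}(y;\mathbb F_p)$. ∎

**Lemma 6.3.** *The minimal part of $\widehat B$ over $\widehat R$ is non-zero and has zero differential.*

*Proof.* By (d), it suffices to prove this for $\widehat C(CF_1^{\otimes p})$.

The complex $CF_1$ is defined over $\Lambda_0$. There it splits into elementary complexes $V_i$. Each $V_i$ either has rank one and zero differential, or has a basis $x,y$ with $dx=q^\lambda y$. By (c), modulo $q^\varepsilon$ the differential is a matrix over $\Bbbk$. So each $\lambda$ is either zero or at least $\varepsilon$. By (b) and $HF^{loc}(\gamma;\Bbbk)\ne0$, not all $V_i$ are contractible.

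As a $\mathbb Z/p$-complex, $CF_1^{\otimes p}$ is the direct sum of the $V_i^{\otimes p}$ and of a complex of the form $\Bbbk[\mathbb Z/p]\otimes W$. The Tate complex of the last summand is contractible. The same is true of $\widehat C(V_i^{\otimes p})$ when $\lambda=0$. If $V_i$ has rank one, $\widehat C(V_i^{\otimes p})$ has rank two and zero differential.

Finally suppose $dx=q^\lambda y$ with $\lambda\ge\varepsilon$, and grade $V_i^{\otimes p}$ by the number of factors $y$. The Tate differential has the form $\partial_0+q^\lambda\partial_1$, where $\partial_0$ and $\partial_1$ are defined over $\Bbbk((u))$, $\partial_0$ preserves this grading, and $\partial_1$ raises it by one.

The homology of $\partial_0$ is spanned by $x^{\otimes p}$, $y^{\otimes p}$ and their multiples by $\theta$. These lie in gradings $0$ and $p$. Transfer the differential to this homology by the homological perturbation lemma, using a contraction that preserves the grading. Each term of the transferred differential that can be non-zero contains $q^\lambda\partial_1$ exactly $p$ times. So it is divisible by $q^{p\lambda}$, which is zero in $\widehat R$. ∎

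### 6.4. Proof of part (1)

Let $r$ be the rank of $D$ over $R$. This is also the rank of $\widehat B$ over $\widehat R$.

By Lemma 6.3, the differential of $\widehat B$ factors through a free module of rank less than $r/2$. So all its minors of size $\lceil r/2\rceil$ vanish. These minors lie in the subring $R\otimes\Bbbk[[u]]$. Setting $u=0$ shows that the corresponding minors for $D$ vanish too.

Lemmas 6.1 and 6.2 now give $q^{\ell\lceil b(D)/2\rceil}=0$ in $R$. This means that $\ell\lceil b(D)/2\rceil\ge p\varepsilon$. Hence
$$\sum_{y\in\mathcal S_p}\dim HF^{loc}(y;\mathbb F_p)\ \ge\ \frac{\varepsilon}{\ell}\,p-b_0 .$$
The constants $\varepsilon$, $\ell$ and $b_0$ do not depend on $p$. This proves (1). ∎

### 6.5. Proof of part (2)

Suppose that $c_1$ is atoroidal. A trivialization of $TM$ along $\gamma$, iterated $p$ times, gives a shift-invariant $\mathbb Z$-grading of $CF_p$ for which $d_{eq}$ has degree one. Then $d_{eq}$ is polynomial in $u$, and we may take $B=CF_p[u]\langle\theta\rangle$.

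Let $\Delta\subset\mathbb Z$ be the set of degrees in which $H(D/\mathfrak mD)\ne0$. By (L2) and the splitting in the proof of Lemma 6.2,
$$\#\Delta\le(2n+2)(\#\mathcal S_p+\#\mathcal F).$$
The module $H^j(D)$ is annihilated by $q^\ell$. It vanishes for $j\notin\Delta$, because the minimal part of $D$ is zero in those degrees. Consider the exact sequences
$$H^{j-2}(B)\xrightarrow{\ u\ }H^j(B)\longrightarrow H^j(D).$$
Since $H^j(B)=0$ for $j\ll0$, induction on $j$ shows that $q^{\ell\cdot\#\Delta}$ annihilates $H(B)$. It therefore annihilates
$$H(\widehat B)=H(B)\otimes_{\Bbbk[u]}\Bbbk((u)).$$
By Lemma 6.3 this is a non-zero free $\widehat R$-module. Hence $\ell\cdot\#\Delta\ge p\varepsilon$, and
$$\#\mathcal S_p\ \ge\ \frac{\varepsilon}{(2n+2)\,\ell}\,p-\#\mathcal F .$$
This completes the proof of Theorem B. ∎

## 7. The linear bound on the number of actions is optimal

Take an essential annulus $\mathbb R/\mathbb Z\times[-3,3]$, with coordinates $(x,y)$, in a closed surface of genus at least two. Choose the area form so that $\dot x=\partial_yH$ there. Let $\alpha$ be the class of the core circle.

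Let $f(y)$ be compactly supported in $(-3,3)$, with $f'=1$ on $[-1,1]$ and $f'<1$ elsewhere. Let $g_0(y)$ be compactly supported in $(-3,3)$, with $f'+g_0'<1$ for $|y|\ge\frac12$. Suppose that $g_0$ has exactly two critical points in $|y|<\frac12$ and is a non-degenerate quadratic near each of them.

Put $g=g_0+\eta\,\phi(y)\cos2\pi x$. Here $\phi$ is supported in $|y|<\frac12$ and equals $1$ near the two critical points, and $\eta>0$ is small. In $|y|<\frac12$, the contractible closed trajectories of $g$ fill two pendulum eyes. Set
$$H_t(x,y)=f(y)+g(x-t,y),$$
extended by zero. Its flow is $\varphi_f^t\circ\varphi_g^t$, and the saddles of the two pendulums give non-degenerate one-periodic orbits in the class $\alpha$.

There are no $p$-periodic orbits in the class $\alpha^p$ in the region $|y|\ge\frac12$, because $\dot x<1$ there. In $|y|<\frac12$, such orbits correspond to the contractible $p$-periodic orbits of $g$.

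The period function of a pendulum is strictly monotone and bounded below by a positive constant. So these orbits consist of four critical points and $O(p)$ circles, and the action is constant on each circle. Thus there are only $O(p)$ action values, and the order of the bound in Theorem A cannot be improved.
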